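\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Mod}{\mathrm{Mod}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Quantum representations and Turaev-Viro invariants]{Quantum representations and a functional equation for Turaev-Viro invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

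\begin{document}

\begin{abstract}
The AMU conjecture predicts that a pseudo-Anosov mapping class has infinite order in the $SO(3)$-quantum representations of every large level. We prove the conjecture for surfaces of genus $0$ and $1$ with any positive number of boundary components. In arbitrary genus, we show that every pseudo-Anosov class of a surface with boundary has infinite order at a set of levels of positive lower density.

Both results come from a functional equation satisfied by the Turaev-Viro invariants of every cusped hyperbolic $3$-manifold. The equation forces these invariants to grow exponentially along a sequence of roots of unity. It also implies that the colored Jones polynomials distinguish every hyperbolic knot from the unknot.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma=\Sigma_{g,n}$ be a compact connected oriented surface of genus $g$ with $n$ boundary components, and let $\Mod(\Sigma)$ be its mapping class group relative to the boundary. Choose an odd level $r\geqslant3$, a primitive $2r$-th root of unity $A$, and a coloring $c$ of the components of $\partial\Sigma$ by elements of $U_r=\{0,2,\dots,r-3\}$. To these data the $SO(3)$-Witten-Reshetikhin-Turaev TQFT \cite{BHMV,Tu} associates a finite dimensional projective representation
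$$\rho_{r,c}:\Mod(\Sigma)\longrightarrow \mathbb{P}\mathrm{Aut}(RT_r(\Sigma,c)).$$
Different choices of $A$ give Galois conjugate representations, so the order of $\rho_{r,c}(f)$ does not depend on $A$. Dehn twists have images of finite order. Andersen, Masbaum and Ueno expected the opposite behavior from pseudo-Anosov classes.

\begin{conjecture}[AMU conjecture \cite{AMU}]\label{AMU}
If $f\in\Mod(\Sigma)$ is pseudo-Anosov, then for every sufficiently large odd $r$ there is a coloring $c$ such that $\rho_{r,c}(f)$ has infinite order.
\end{conjecture}

The conjecture was proved for $\Sigma_{0,4}$ in \cite{AMU} and for $\Sigma_{1,1}$ by Santharoubane \cite{San12}. On other surfaces it has been verified for special mapping classes. Egsgaard and J{\o}rgensen \cite{EJ} and Santharoubane \cite{San17} treated certain classes in genus zero, and March\'e and Santharoubane \cite{MS} treated certain point-pushing maps.

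Detcherry and Kalfagianni \cite{DK} showed that $f$ satisfies the conjecture whenever the Turaev-Viro invariants $TV_r(M_f,e^{2\pi i/r})$ of its mapping torus grow exponentially, and they used this to construct infinite families of examples. Further families appear in \cite{BDKY,DK2,KM,Ku}. The growth hypothesis would follow from the volume conjecture of Chen and Yang \cite{CY}, which has been established for particular families of manifolds; see \cite{BDKY,DKY,Shen}. Recently Detcherry \cite{Det} proved by arithmetic methods that the conclusion of Conjecture \ref{AMU} holds at all large prime levels for elements of the derived subgroup of the Johnson kernel.

Our aim is to obtain results that apply to every pseudo-Anosov class, with no growth hypothesis.

\begin{theorem}\label{allgenus}
Let $n\geqslant1$ and let $f\in\Mod(\Sigma_{g,n})$ be pseudo-Anosov. The set of odd $r$ for which $\rho_{r,c}(f)$ has infinite order for some $c$ has positive lower density.
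\end{theorem}

In low genus we can pass from one such level to all large levels.

\begin{theorem}\label{lowgenus}
The AMU conjecture holds for $\Sigma_{0,n}$ and for $\Sigma_{1,n}$, for every $n\geqslant1$.
\end{theorem}

We do not prove the whole conjecture. For $g\geqslant2$ we do not reach all large levels, and closed surfaces are not treated.

The main idea is to consider all roots of unity together. Let $M$ be an oriented cusped hyperbolic $3$-manifold of finite volume. The state sum that defines its $SO(3)$-Turaev-Viro invariants makes sense at $q=e^{\pi i\tau}$ for every rational $\tau$. It gives a function $TV:\QQ\to\RR$ of period $1$, with
$$TV(s/r)=TV_r\big(M,(-1)^se^{\pi is/r}\big)\qquad\text{for $r\geqslant 3$ odd and }\gcd(s,r)=1.$$
This function equals $1$ at fractions with denominator $2$ or $3$.

\begin{theorem}\label{functional}
Let $M$ be as above. There are an even integer $a>0$, an integer $k\geqslant1$, constants $t_0,C>0$, and real-analytic functions $c_0,\dots,c_{k-1}:(0,t_0)\to\C$ with the following property. If $\gamma(t)=1/(a+t)$, then for all rational $t\in(0,t_0)$
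$$TV(1/t)=\sum_{j=0}^{k-1}c_j(t)\,TV(\gamma^j(t)),\qquad\text{and}\qquad |c_j(t)|\leqslant t^{-C}\exp\Big(-\frac{\vol(M)}{\pi t}\Big).$$
\end{theorem}

Choosing $t$ so that the left side equals $1$ forces one of the invariants on the right to be large.

\begin{corollary}\label{growth}
There are $b>0$ and a set $\mathcal R$ of odd integers, of positive lower density, such that for each $r\in\mathcal R$ we have $|TV_r(M,q)|\geqslant e^{br}$ for some primitive $r$-th root of unity $q$.
\end{corollary}

\begin{corollary}\label{unknot}
No hyperbolic knot in $S^3$ has the same colored Jones polynomials as the unknot.
\end{corollary}

The proof of Theorem \ref{functional} has three steps. First we express $TV(1/t)$ through finitely many modified state sums at $t$, with coefficients given by integrals of the double sine function. Next we bound these coefficients using the dihedral angles of $M$. Finally we eliminate the modified sums by iterating $\gamma$, using that they span a finite dimensional space.

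Several of the ingredients have known antecedents. The first step is modeled on the matrix-valued quantum modularity and the quadratic relations of Garoufalidis and Zagier \cite{GZ}, developed further in \cite{GW,Wh}, and on the evaluation of state integrals at rational points by Garoufalidis and Kashaev \cite{GK}. A reciprocity law for quantum factorials was used by Bettin and Drappeau \cite{BD} to study the Kashaev invariants of particular knots. Controlling state integrals by angle structures goes back to Andersen and Kashaev \cite{AK}. Our integrands are closely related to those of Liu, Ming, Sun, Wu and Yang \cite{LMSWY}. The passage from large traces to infinite order is that of \cite{DK}, and the use of a generic quantum parameter in low genus follows \cite{AMU,San12}.

The paper is organized as follows. Section \ref{sec:TQFT} collects the facts we need about the TQFT and the state sum. In Section \ref{sec:AMU} we deduce all the other results from Theorem \ref{functional}. Section \ref{sec:recip} establishes the reciprocity formula. In Section \ref{sec:angles} we estimate its coefficients and prove Theorem \ref{functional}.

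\section{TQFT properties and Turaev-Viro state sums}\label{sec:TQFT}

\subsection{Quantum representations}\label{sec:reps}
We refer to \cite{BHMV,Tu} for the following standard facts. The dimension of $RT_r(\Sigma,c)$ is bounded by a polynomial in $r$, uniformly in $c$. We always use the linear lifts of $\rho_{r,c}(f)$ provided by the TQFT. They are defined up to roots of unity, and their determinants have modulus $1$, because Dehn twists generate $\Mod(\Sigma)$. Hence $\rho_{r,c}(f)$ has infinite projective order as soon as it has an eigenvalue of modulus greater than $1$.

We write $TV_r$ for the $SO(3)$ invariant, which is denoted $TV'_r$ in \cite{DKY}. The next formula is derived in \cite[proof of Theorem 1.2]{DK} from \cite{BePe} and \cite[Theorem 3.1]{DKY}. It is stated there for $A=e^{\pi i/r}$, and Galois conjugation gives the other roots.

\begin{theorem}\label{trace}
For $f\in\Mod(\Sigma)$, $r\geqslant3$ odd, and any primitive $2r$-th root of unity $A$,
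$$TV_r(M_f,A^2)=\sum_c|\Tr\,\rho_{r,c}(f)|^2.$$
\end{theorem}

In genus one we will also use odd colors. In the Temperley-Lieb category at $A$, modulo negligible morphisms, the color $r-2$ is invertible and transparent, with twist and dimension $1$. Identifying it with the trivial color gives the modular category of even colors, on which the $SO(3)$-theory is based \cite{Br}. An odd color $k$ then becomes the even color $r-2-k$. Consequently banded tangles in a thickened surface induce linear maps between state spaces of marked surfaces, and these maps satisfy the Kauffman relations. The torus with one marked point of odd color $k$ has a state space of dimension $(k+1)/2$.

\subsection{The state sum}
Fix an ideal triangulation of a cusped manifold $M$, with $N$ tetrahedra. It has $N$ edges and $2N$ faces. Put $d=2N$. We use coordinates $m=(m_e,m_\Delta)\in\Z^d$ indexed by the edges and the tetrahedra; the edge $e$ has color $2m_e$.

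For a tetrahedron, let $t_1,\dots,t_4$ be the sums of the edge variables over its four faces. Let $u_1,u_2,u_3$ be the sums over its three quadrilaterals, each of which omits a pair of opposite edges. We list linear forms $\lambda_1,\dots,\lambda_p$ on $\Z^d$, each with a shift $\delta_\nu$ and an exponent $\varepsilon_\nu$:
$$\begin{array}{l|c|c|c}
 &\lambda_\nu&\delta_\nu&\varepsilon_\nu\\ \hline
\text{each face, with edge variables }a,b,c& a+b-c,\ \ b+c-a,\ \ c+a-b&0&+1\\
 &a+b+c&1&-1\\ \hline
\text{each tetrahedron, with }z=m_\Delta& z-t_i\ (1\leqslant i\leqslant4),\ \ u_k-z\ (1\leqslant k\leqslant3)&0&-1\\
 &z&1&+1
\end{array}$$
Set $\ell_\nu=\lambda_\nu+\delta_\nu$ and $\sigma=\sum\delta_\nu\lambda_\nu$. For $\tau=s/r$ in lowest terms, put $q=e^{\pi i\tau}$, $\{n\}=2\sin(\pi n\tau)$ and $\{n\}!=\{1\}\cdots\{n\}$. Define
$$F_\tau(m)=(-1)^{\sigma(m)}\prod_\nu\big(\{\ell_\nu(m)\}!\big)^{\varepsilon_\nu}\quad\text{if }0\leqslant\ell_\nu(m)\leqslant r-1\text{ for all }\nu,$$
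and $F_\tau(m)=0$ otherwise. This is a finitely supported function of $m$. Put
\begin{equation}\label{statesum}
TV(\tau)=\sum_{m\in\Z^d}F_\tau(m)\prod_e\{2m_e+1\}.
\end{equation}
For $r\geqslant 3$ odd and $s$ even this is $TV_r(M,q)$. Indeed, it is \cite[Definition 2.8]{DKY} with the theta and tetrahedral coefficients written out; the factorials of the edge colors cancel, and so do the powers of $\{1\}$.

\begin{lemma}\label{parity}
\begin{enumerate}
\item We have $\sum\varepsilon_\nu=-2N$ and $\sum\varepsilon_\nu\lambda_\nu=0$.
\item The form $B(m,m')=\sum\varepsilon_\nu\lambda_\nu(m)\lambda_\nu(m')$ takes even values, and $B(m,m)/2\equiv\sigma(m)$ modulo $2$.
\item We have $TV(\tau+1)=TV(\tau)$. If $r=2$ or $3$, then $TV(\tau)=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the table, since $\sum t_i=\sum u_k$.

A face contributes $a^2+b^2+c^2-2(ab+bc+ca)$ to $B(m,m)/2$. A tetrahedron contributes $-3z^2+4z\sum m_e-2\sum_{e\leqslant e'}m_em_{e'}$, with sums over its six edges. This gives (2).

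Replacing $\tau$ by $\tau+1$ multiplies $F_\tau(m)$ by $-1$ to the power $\sum\varepsilon_\nu\ell_\nu(\ell_\nu+1)/2$. By (1) and (2) this exponent is congruent to $2\sigma(m)+N$ modulo $2$. Each of the $N$ edge factors also changes sign, so $TV$ is periodic. For $r=2,3$ only $m=0$ contributes to \eqref{statesum}, and its term is $1$.
\end{proof}

\subsection{State sums with insertions}
Put $x_k=q^{2m_k}$ for $1\leqslant k\leqslant d$, and for $\kappa\in\Z^d$ define
$$Z_\kappa(\tau)=\sum_mF_\tau(m)\,x^\kappa .$$
These functions have period $2$. Expanding the edge factors in \eqref{statesum} gives
\begin{equation}\label{signs}
TV(\tau)=\sum_{\kappa}\Big(\prod_e-i\kappa_e\,q^{\kappa_e}\Big)Z_\kappa(\tau),
\end{equation}
where the sum is over all $\kappa$ with $\kappa_e=\pm1$ and $\kappa_\Delta=0$.

Let $\mathcal V$ be the space of complex functions on $\QQ\cap(0,1)$, modulo those with finite support. It is a vector space over $\C(q)$. The following is an instance of the finiteness theorem for $q$-holonomic modules \cite{Sab}. We include a proof because of the truncation at roots of unity.

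\begin{lemma}\label{finite}
The functions $Z_\kappa$, $\kappa\in\Z^d$, span a finite dimensional subspace of $\mathcal V$.
\end{lemma}
\begin{proof}
We work over $\C(q)$, and ignore functions supported on finitely many values of $\tau$. Let $\phi_\pm(n)=(\{n\}!)^{\pm1}$ for $0\leqslant n\leqslant r-1$, and $\phi_\pm(n)=0$ otherwise. Since $\{0\}=\{r\}=0$, for all $n\in\Z$ we have
$$\{n+1\}\phi_+(n+1)=\{n+1\}^2\phi_+(n),\qquad \{n+1\}^2\phi_-(n+1)=\{n+1\}\phi_-(n).$$
Let $Y$ be multiplication by $q^n$ and let $L$ be the shift $n\mapsto n+1$. The quantum torus generated by $Y^{\pm1},L^{\pm1}$ is a domain, and each $\phi_\pm$ is killed by a nonzero element of it. So the functions $Y^aL^b\phi_\pm$ with $|a|,|b|\leqslant h$ span a space of dimension $O(h)$.

Now put $\Phi(n_1,\dots,n_p)=\prod\phi_{\varepsilon_\nu}(n_\nu)$. Let $\mathcal M_h$ be the span of the functions $Y^aL^b\Phi$, where $a,b\in\Z^p$ have entries bounded by $h$, and let $\mathcal M=\bigcup\mathcal M_h$. Then $\dim\mathcal M_h\leqslant Ch^p$. Define $\mathsf S:\mathcal M\to\mathcal V$ by
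$$\mathsf S(\Phi')=\sum_m(-1)^{\sigma(m)}\Phi'(\ell_1(m),\dots,\ell_p(m)).$$
Each $2m_k$ is an integer combination of the $\lambda_\nu(m)$. Hence $\lambda=(\lambda_1,\dots,\lambda_p)$ is injective, and $\mathsf S(\mathcal M)$ contains every $Z_\kappa$.

Let $E_1,\dots,E_p$ consist of the $d$ shifts $L^{\lambda(e_k)}$, where $e_k$ is the standard basis of $\Z^d$, and the $p-d$ operators $Y^a$, where $a$ runs over a basis of the integer relations $\sum a_\nu\lambda_\nu=0$. These monomials commute, and each $\mathsf SE_j$ is a nonzero multiple of $\mathsf S$. Their exponent vectors are independent. So there are monomials $E'_1,\dots,E'_p$ such that $E'_j$ commutes with $E_i$ for $i\neq j$, and commutes with $E_j$ up to a nontrivial power of $q$.

Suppose that $\xi_1,\dots,\xi_l$ are independent linear functionals on $\mathsf S(\mathcal M)$. Choose $h_0$ so that the $\xi_i\mathsf S$ are independent on $\mathcal M_{h_0}$. The functionals $\xi_i\mathsf SE'^\alpha$, with $\alpha\in\{0,\dots,h-1\}^p$, are joint eigenvectors for composition with the $E_j$, and their eigenvalues determine $\alpha$. Any one value of $\alpha$ can be isolated by a polynomial of degree less than $h$ in each $E_j$. These $lh^p$ functionals are therefore independent on $\mathcal M_{h_0+C'h}$, where $C'$ does not depend on $l$ or $h$. Thus $lh^p\leqslant C(h_0+C'h)^p$, and letting $h\to\infty$ bounds $l$.
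\end{proof}

\section{From the functional equation to the AMU conjecture}\label{sec:AMU}

In this section we assume Theorem \ref{functional} and derive the other statements of the Introduction.

\subsection{Exponential growth and infinite order}

\begin{proof}[Proof of Corollary \ref{growth}]
Let $h$ be a large integer prime to $6$ and take $t=3/h$. Then $\gamma^j(t)=r_{j-1}/r_j$ in lowest terms, where
$$r_{-1}=3,\qquad r_0=h,\qquad r_{j+1}=ar_j+r_{j-1}.$$
Since $a$ is even, all the $r_j$ are odd. For $0\leqslant j<k$, the integer $r_j$ is an increasing affine function of $h$, and $r_j\leqslant\Lambda h$ for a constant $\Lambda$. We have $TV(1/t)=1$ by Lemma \ref{parity}. So Theorem \ref{functional} gives some $j<k$ with
$$|TV(r_{j-1}/r_j)|\geqslant k^{-1}(3/h)^{C}\exp\big(h\,\vol(M)/3\pi\big).$$
For large $h$ this exceeds $e^{br_j}$, where $b=\vol(M)/(4\pi\Lambda)$. Let $\mathcal R$ be the set of levels $r_j$ obtained in this way. Each of them arises from at most $k$ values of $h$, so $\mathcal R$ has lower density at least $1/(3k\Lambda)$.
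\end{proof}

\begin{proof}[Proof of Theorem \ref{allgenus}]
By Thurston's theorem \cite{Th}, the interior of $M_f$ is a cusped hyperbolic manifold of finite volume. Let $r\in\mathcal R$, and choose $A$ so that $A^2$ is the root given by Corollary \ref{growth}. The quantity $\sum_c(\dim RT_r(\Sigma,c))^2$ grows polynomially in $r$. So for large $r\in\mathcal R$, Theorem \ref{trace} gives a coloring with $|\Tr\,\rho_{r,c}(f)|>\dim RT_r(\Sigma,c)$. Then $\rho_{r,c}(f)$ has an eigenvalue of modulus greater than $1$, and hence has infinite order.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unknot}]
Normalize the colored Jones polynomials so that the unknot has $J_i=(A^{2i}-A^{-2i})/(A^2-A^{-2})$. By \cite[Theorems 1.1 and 2.9]{DKY}, for any knot $K$, odd $r$ and primitive $2r$-th root $A$,
$$TV_r(S^3\smallsetminus K,A^2)=\frac{|A^2-A^{-2}|^2}{r}\sum_{i=1}^{(r-1)/2}|J_{K,i}(A^4)|^2 .$$
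If $K$ has the colored Jones polynomials of the unknot, the right side is at most $2$. By Corollary \ref{growth}, $K$ is not hyperbolic.
\end{proof}

\subsection{Surfaces of genus zero and one}
Let $g\leqslant1$ and let $\widehat\Sigma$ be the sphere or torus obtained by capping $\partial\Sigma$ with disks. Let $E^0_r$ be the state space of the unmarked sphere if $g=0$. If $g=1$, let it be the state space of the torus with one point of color $1$, placed in the first capping disk. In both cases $\dim E^0_r=1$.

\begin{lemma}\label{scalar}
A banded tangle in $\widehat\Sigma\times[0,1]$ from this marking to itself acts on $E^0_r$ by a Laurent polynomial in $A$ that does not depend on $r$.
\end{lemma}
\begin{proof}
For $g=0$ the scalar is the Kauffman bracket. For $g=1$ the tangle consists of one arc and some closed components. Changing a crossing of a diagram alters it by a unit and by diagrams with fewer crossings. By induction we may therefore assume that the arc is monotone and passes over all the closed components. After resolving the crossings among the latter, the tangle is a product of simple closed curves in the punctured torus and a one-strand banded braid.

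Translations of the torus undo the braid up to framing, so it acts by a power of $-A^3$ that does not depend on $r$. A trivial curve acts by $-A^2-A^{-2}$, and a peripheral curve by $-A^4-A^{-4}$. All nonseparating curves are related by mapping classes, so they act by the same scalar. The only even color $j$ for which $(j,j,r-3)$ is admissible satisfies $2j+2=r\pm1$. As $A^r=-1$, this scalar is $-A^{2j+2}-A^{-2j-2}=A+A^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lowgenus}]
Let $f$ be pseudo-Anosov. The proof of Theorem \ref{allgenus} provides a level $r_0$, a root $A_0$ and a coloring $c$ such that $\rho_{r_0,c}(f)$ has an eigenvalue of modulus greater than $1$. Put $\hat c=c$ if $g=0$, and $\hat c=(r_0-2-c_1,c_2,\dots,c_n)$ if $g=1$. For odd $r\geqslant r_0$, let $E_r$ be the state space of $\widehat\Sigma$ with the centers of the capping disks colored by $\hat c$. Thus $E_r=RT_r(\Sigma,c^{(r)})$, where
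$$c^{(r)}=c\ \text{ if }g=0,\qquad c^{(r)}=(c_1+r-r_0,c_2,\dots,c_n)\ \text{ if }g=1.$$
The dimension of $E_r$ is bounded by a constant $D$. For $g=1$ this holds because the tensor product of the colors $\hat c_i$ is a sum of boundedly many odd colors $k\leqslant\sum\hat c_i$, each contributing $(k+1)/2$.

All linear maps $E^0_{r_0}\to E_{r_0}$ and $E_{r_0}\to E_{r_0}^0$ are linear combinations of maps induced by tangles in $\widehat\Sigma\times[0,1]$, with Jones-Wenzl idempotents at the marked points. Indeed, they are spanned by connected cobordisms containing even-colored graphs, and surgery reduces every such cobordism to the cylinder. An even-colored graph in the cylinder is a combination of tangles. For $g=1$ we first add an arc of color $r_0-2$ joining the two marked points that carry odd colors.

Let $\hat f$ be the extension of $f$ to $\widehat\Sigma$. For tangles $L,L'$ of the two kinds, Lemma \ref{scalar} shows that $L'\circ\hat f^m(L)$ acts on $E_r^0$ by a scalar $a_m(A)$ independent of $r$. It lies in the principal ideal domain $\mathcal A$ obtained from $\C[A^{\pm1}]$ by inverting the quantum integers $[1],\dots,[r_0-2]$. Since $\hat f$ acts on $E^0_r$ by a scalar of modulus $1$, we have
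$$L'\circ\rho_{r,c^{(r)}}(f)^m\circ L=\mu^m a_m(A),\qquad|\mu|=1,$$
where $\mu$ may depend on $r$ and $A$. We can therefore choose $L,L'$ so that the series $\sum_{m\geqslant0}a_m(A_0)T^m$ has radius of convergence less than $1$.

The Hankel matrix $(a_{i+j}(A))$ has rank at most $D$ at infinitely many values of $A$, hence over $\C(A)$. So $\sum a_m(A)T^m$ is a rational function $P/Q$ of $T$, with $P,Q$ coprime and $Q(A,0)=1$. By Fatou's lemma on rational power series over a principal ideal domain, $P,Q\in\mathcal A[T]$.

Now $Q(A_0,T)$ has a zero in $|T|<1$. The same is then true of $Q(A,T)$ for all $A$ in an arc of the unit circle around $A_0$. Outside a finite set of values of $A$, the polynomials $P(A,T)$ and $Q(A,T)$ have no common zero. Primitive $2r$-th roots of unity become equidistributed as $r\to\infty$, so for every large odd $r$ the arc contains one outside this finite set. At that root the sequence $a_m(A)$ grows exponentially along a subsequence. Hence $\rho_{r,c^{(r)}}(f)$ has an eigenvalue of modulus greater than $1$, and has infinite order.
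\end{proof}

\section{A reciprocity formula}\label{sec:recip}

From now on, constants may depend on the triangulation. For $\eta\in\RR^d$ we write $|\eta|=\sum|\eta_k|$.

\subsection{The double sine function}
For $\tau>0$ let $S(x)=S(x;\tau)$ be the double sine function (see \cite{KK}, where its reciprocal is used). It is meromorphic, and in the strip $0<\Re x<1+\tau$ it is given by
\begin{equation}\label{Sint}
\log S(x)=\int_0^\infty\Big(\frac{\sinh((1+\tau-2x)t)}{2\sinh(\tau t)\sinh t}-\frac{1+\tau-2x}{2\tau t}\Big)\frac{dt}{t}.
\end{equation}
It satisfies
\begin{equation}\label{Sshift}
S(x+\tau)=2\sin(\pi x)S(x),\qquad S(x+1)=2\sin(\pi x/\tau)S(x),\qquad S(\tau)=\sqrt\tau .
\end{equation}
For $0\leqslant\beta\leqslant1$ and $\eta\in\RR$ put
\begin{equation}\label{Psi}
\Psi(\beta,\eta)=\int_\beta^{1/2}\log|2\sin\pi(s+i\eta)|\,ds=\pi\big(\tfrac12-\beta\big)|\eta|+\frac1{2\pi}\Im\mathrm{Li}_2\big(e^{2\pi i\beta-2\pi|\eta|}\big).
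\end{equation}
This function is even in $\eta$, and $\Psi(1-\beta,\eta)=-\Psi(\beta,\eta)$.

\begin{lemma}\label{Sest}
\begin{enumerate}
\item Uniformly for $0<\tau\leqslant1/4$, $\tau\leqslant\beta\leqslant1-\tau$ and $\eta\in\RR$,
$$\log|S(\beta+i\eta)|=-\Psi(\beta,\eta)/\tau+O(1+|\eta|+|\log\tau|).$$
\item The function $S(\frac{1+b^2}2+b\xi;b^2)$ extends holomorphically to the region where $\Re b>0$ and $|\Re\xi|<\frac12\Re(b+b^{-1})$. There
$$\log\big|S\big(\tfrac{1+b^2}2+b\xi;b^2\big)\big|=\pi\,\Re\xi\,|\Im\xi|+O(1),$$
locally uniformly in $(b,\Re\xi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose first that $\alpha=\frac{1+\tau}2-\beta$ satisfies $|\alpha|\leqslant\tau$. The real part of the bracket in \eqref{Sint} is
$$\frac{\sinh(2\alpha t)\cos(2\eta t)}{2\sinh(\tau t)\sinh t}-\frac{\alpha}{\tau t}.$$
This is $O(t+(1-\cos2\eta t)/t)$ for $t\leqslant1$ and $O(1/t)$ for $t\geqslant1$. Hence $\log|S|=O(1+|\eta|)$.

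In general, the first equation of \eqref{Sshift} moves $\beta$ into this range in steps of length $\tau$. This produces a Riemann sum for the integral in \eqref{Psi}. The integrand is monotone on each side of $1/2$, and is $O(1+|\eta|+|\log\tau|)$ on $[\tau,1-\tau]$. The estimate follows.

(2) After rescaling $t$, the integral \eqref{Sint} is $-1/4$ times the average of the integrals of $e^{2\xi t}/(t\sinh(bt)\sinh(t/b))$ along two horizontal lines just above and just below $\RR$. This gives the continuation. If $\Im\xi\geqslant0$, the upper integral is bounded, and the residue at $0$ is $2\xi^2+O(1)$. Thus $\log S=-\pi i\xi^2/2+O(1)$. The case $\Im\xi\leqslant0$ is symmetric.
\end{proof}

\subsection{Reciprocity for a single term}
For $y\in\C^d$ and $\kappa\in\Z^d$ put
$$X_\nu(y)=\lambda_\nu(y)-\delta_\nu+(1+\delta_\nu)\tau,\qquad G_\kappa(y)=e^{-2\pi i\kappa\cdot y/\tau}\prod_\nu S(X_\nu(y))^{-\varepsilon_\nu}.$$
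For $c>0$ let
$$\Omega(c)=\{\theta\in\RR^d:\ c<\lambda_\nu(\theta)-\delta_\nu<1-c\ \text{ for all }\nu\}.$$
If $\theta\in\Omega(c)$, then each coordinate of $\theta$ is at distance more than $c$ from $\Z$. Indeed, $\theta_\Delta$ is one of the forms, and $2\theta_e$ is a sum of two forms with $\delta_\nu=0$. For $\theta\in\Omega(4\tau)$, Lemma \ref{Sest}(1) gives
\begin{equation}\label{Gest}
\begin{gathered}
\log|G_\kappa(\theta+i\eta)|=U_\kappa(\theta,\eta)/\tau+O(1+|\eta|+|\log\tau|),\\
U_\kappa(\theta,\eta)=2\pi\kappa\cdot\eta+\sum_\nu\varepsilon_\nu\Psi\big(\lambda_\nu(\theta)-\delta_\nu,\lambda_\nu(\eta)\big).
\end{gathered}
\end{equation}
By \eqref{Psi}, changing the arguments $\lambda_\nu(\theta)-\delta_\nu$ by $O(\tau)$ within $[0,1]$ affects only the error term.

\begin{lemma}\label{term}
Let $\tau>0$ be rational, let $m,m'\in\Z^d$, and suppose that $y=m\tau-m'$ lies in $\Omega(4\tau)$. Then
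$$F_\tau(m)\,G_\kappa(y)=(-\tau)^NF_{1/\tau}(m')\,e^{2\pi i\kappa\cdot m'/\tau}.$$
\end{lemma}
\begin{proof}
Write $\tau=s/r$, $n=\ell_\nu(m)$ and $n'=\ell_\nu(m')$. The hypothesis gives $0<n\tau-n'<1$. So $0\leqslant n\leqslant r-1$ if and only if $0\leqslant n'\leqslant s-1$, and the two sides vanish together.

Otherwise note that $(n+1)\tau=X_\nu(y)+n'$. Computing $S$ at this point with each of the two equations in \eqref{Sshift} gives
$$\sqrt\tau\,\{n\}!=(-1)^{nn'}\{n'\}_{1/\tau}!\ S(X_\nu(y)),$$
where the subscript means that $\tau$ is replaced by $1/\tau$. Raise this to the power $\varepsilon_\nu$ and multiply over $\nu$. By Lemma \ref{parity}, $\sum\varepsilon_\nu=-2N$ and $\sum\ell_\nu(m)\ell_\nu(m')\equiv\sigma(m)+\sigma(m')+N$ modulo $2$. Finally $e^{-2\pi i\kappa\cdot y/\tau}=e^{2\pi i\kappa\cdot m'/\tau}$.
\end{proof}

\subsection{Reciprocity for the state sums}
Put $w_k=e^{2\pi iy_k}$ and $w^{\lambda}=e^{2\pi i\lambda(y)}$.

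\begin{proposition}\label{recip}
There are constants $C_0,L_0\geqslant4$ and, for each integer $K\geqslant1$, finitely many rational functions $g_{K,\mu}(q,w)$, indexed by elements $\mu\in\Z^d$, with the following properties. Let $\tau>0$ and $\theta\in\Omega(C_0\tau)$.
\begin{enumerate}
\item At $y=\theta+i\eta$ we have $|g_{K,\mu}|\leqslant\tau^{-C_K}e^{(L_0-2\pi K)|\eta|}$, where $C_K$ does not depend on $\tau$ or $\theta$.
\item Suppose that $G_\kappa(\theta+i\eta)=O(e^{L|\eta|})$, where $L\geqslant0$ and $K\geqslant L+L_0$. Then the integrals
$$W_\mu(\tau)=\tau^{-N}\int_{\theta+i\RR^d}g_{K,\mu}(q,w)\,G_\kappa(y)\,dy$$
are unchanged by small variations of $\theta$, and are real-analytic in a neighborhood of $\tau$.
\item If in addition $\tau$ is rational, then $Z_\kappa(1/\tau)=\sum_\mu W_\mu(\tau)Z_\mu(\tau)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{term}, $Z_\kappa(1/\tau)$ is a sum of values of $F_\tau(m)G_\kappa(y)$ at points where $x=w$. We convert this sum into integrals by a residue computation, organized by a Koszul complex.

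\smallskip
\emph{Step 1: the difference equations.}
Let $\mathcal O$ be the ring obtained from $\C[q^{\pm1},w^{\pm1}]$ by inverting all the elements $1-q^{2j}w^{\lambda_\nu}$, $j\in\Z$. By \eqref{Sshift}, the ratio $R_k=G_\kappa(y)/G_\kappa(y+\tau e_k)$ is a product of sines and their inverses, and it does not depend on $\kappa$. The half-integer powers of $w$ in these sines combine to an integer power, because $B$ is even. So $R_k=R_k(w)$ is a unit of $\mathcal O$.

At $y=m\tau$ we have $2\sin\pi X_\nu(y)=(-1)^{\delta_\nu}\{\ell_\nu(m)+1\}$. Hence $F_\tau(m+e_k)=R_k(x)F_\tau(m)$ whenever no $\ell_\nu(m)$ is within a fixed distance of a multiple of $r$. Let $\Pi$ be a high power of $\prod_\nu\prod_{|j|\leqslant J}(1-q^{2j}x^{\lambda_\nu})$, with $J$ large. Then $\Pi R_k$ is a Laurent polynomial, and
\begin{equation}\label{rec}
\Pi(x)F_\tau(m+e_k)=(\Pi R_k)(x)F_\tau(m)
\end{equation}
for \emph{all} $m$ and $\tau$, since both sides vanish at the remaining points.

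\smallskip
\emph{Step 2: a Koszul cycle.}
Let $\mathcal F$ be the $\C[q^{\pm1},x^{\pm1}]$-module of functions of $(m,\tau)$ generated by the translates $F_\tau(m+\alpha)$, $\alpha\in\Z^d$. Let $\mathcal P=\mathcal F\otimes_{\C[q^{\pm1}]}\mathcal O\mathbf G$, where $\mathbf G$ is a formal generator. Given $\tau$ and $\kappa$, an element of $\mathcal P$ becomes a function of $(m,y)$ on substituting $G_\kappa$ for $\mathbf G$. The shift $(m,y)\mapsto(m+e_k,y+\tau e_k)$ corresponds to an automorphism $T_k$ of $\mathcal P$, with $T_k\mathbf G=R_k^{-1}\mathbf G$. The $2d$ operators
$$M_k=x_k/w_k-1,\qquad D_k=T_k-1$$
commute. Let $\mathcal K$ be their Koszul complex. It is $\mathcal P$ tensored with the exterior algebra on generators $\xi_k,\xi'_k$, and its differential is given by $\partial\xi_k=M_k$ and $\partial\xi'_k=D_k$.

The module $\mathcal F\otimes\C[q^{\pm1},w^{\pm1}]$ consists of the Laurent polynomials in the $x_k/w_k$ with coefficients in $\mathcal F$, and $\mathcal P$ is a localization of it. So the Koszul complex of $M_1,\dots,M_d$ alone is a resolution of $\overline{\mathcal P}=\mathcal P/\sum M_k\mathcal P$. It follows that the projection from $\mathcal K$ to the Koszul complex of $D_1,\dots,D_d$ on $\overline{\mathcal P}$ is a quasi-isomorphism.

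Let $h_0=F\otimes\mathbf G$. In $\overline{\mathcal P}$ we may replace $x$ by $w$ in polynomial coefficients. Thus \eqref{rec} gives $\Pi(w)T_kh_0=\Pi(w)h_0$ there. As $\Pi(w)$ is invertible, $D_kh_0=0$ in $\overline{\mathcal P}$ for all $k$. Hence there is a $d$-cycle $\mathbf c\in\mathcal K$ whose coefficient of $\xi'_1\cdots\xi'_d$ is congruent to $h_0$ modulo $\sum M_k\mathcal P$. After subtracting a boundary, we may assume that this coefficient equals $h_0$.

The cycle $\mathbf c$ does not depend on $\tau$, $\kappa$ or $K$. Below we use only its coefficients and their images under products of distinct operators among the $M_k,D_k$. These are finitely many elements of $\mathcal P$. Take $C_0$ large enough that their denominators do not vanish when $\Re y\in\theta+[-2\tau,2\tau]^d$, and that this cube lies in $\Omega(4\tau)$. By \eqref{Gest}, under the hypothesis of (2) all these functions are $O(e^{(L+L_1)|\Im y|})$ there, for a constant $L_1$. We will take $L_0$ large compared with $L_1$.

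\smallskip
\emph{Step 3: a residue identity in one variable.}
Let $\tau=s/r$, and suppose for now that no coordinate of $\theta$ lies in $\frac1r\Z$. Fix $k$ and omit it from the notation. Put
$$\chi(w)=(w-2+w^{-1})^K,\qquad H(x,w)=\chi(x)/\chi(w).$$
For a function $h(m,y)$ as in Step 2, define
\begin{align*}
\mathsf C(h)&=\sum_m\int\frac{H(x,w)}{x/w-1}\,h\,dy,&
\mathsf I(h)&=\sum_m\int H(x,w)\,h\,dy,\\
\mathsf J(h)&=\sum_m\int\frac{H(q^{-2}x,q^{-2}w)-H(x,w)}{x/w-1}\,h\,dy,&
\mathsf R(h)&=\sum_{\substack{m,\ y:\ w=x,\\ \theta<y<\theta+\tau}}h(m,y).
\end{align*}
The integrals are taken upward along $\Re y=\theta$. They converge because $1/\chi(w)=O(e^{-2\pi K|\Im y|})$. We claim that
\begin{equation}\label{homotopy}
\mathsf C(Mh)=\mathsf I(h),\qquad \mathsf C(Dh)=\mathsf J(h)-\mathsf R(h),\qquad\mathsf R(Mh)=0.
\end{equation}
The first and last identities are immediate. For the second, change variables in $\mathsf C(Th)$ to get an integral of $h$ along $\Re y=\theta+\tau$, and move the contour back to $\Re y=\theta$. The only poles crossed are those of $1/(x/w-1)$. They have residue $-1/2\pi i$, and $H(q^{-2}x,q^{-2}w)=1$ at each of them.

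The kernels of $\mathsf I$ and $\mathsf J$ have no pole at $x=w$. Each is a finite sum of products of a monomial in $x$ with a rational function of $q$ and $w$. These rational functions have denominators dividing $\chi(w)\chi(q^{-2}w)$ and are $O(e^{-2\pi K|\Im y|})$. For $\mathsf J$ this holds because
$$\frac{\chi(q^{-2}x)\chi(w)-\chi(x)\chi(q^{-2}w)}{x/w-1}$$
is a Laurent polynomial whose degrees in $w$ lie in $[-K,K]$.

\smallskip
\emph{Step 4: the formula.}
Define two cochains of degree one in the $k$-th variable by
$$\omega_k(h\xi_k+h'\xi_k')=\mathsf I_k(h)+\mathsf J_k(h'),\qquad\omega'_k(h\xi_k+h'\xi'_k)=\mathsf R_k(h').$$
By \eqref{homotopy}, $\omega'_k$ is a cocycle and $\omega_k-\omega'_k=\mathsf C_k\partial$, so $\omega_k$ is a cocycle too. Operations in different variables commute, by Fubini's theorem. Therefore replacing one factor $\omega'_k$ by $\omega_k$ in a tensor product of these cocycles changes the product by a coboundary. Since $\mathbf c$ is a cycle,
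\begin{equation}\label{cocycles}
\mathsf R_1\cdots\mathsf R_d(h_0)=(\omega'_1\otimes\dots\otimes\omega'_d)(\mathbf c)=(\omega_1\otimes\dots\otimes\omega_d)(\mathbf c).
\end{equation}

For each $m'\in\Z^d$ there is exactly one $m\in\Z^d$ with $m\tau-m'\in\theta+(0,\tau)^d$. By Lemma \ref{term}, the left side of \eqref{cocycles} is $(-\tau)^NZ_\kappa(1/\tau)$. By Step 3, the right side is a finite sum of terms
$$\Big(\sum_mx^\mu F_\tau(m+\alpha)\Big)\int_{\theta+i\RR^d}g(q,w)\,G_\kappa(y)\,dy,$$
and the first factor is $q^{-2\alpha\cdot\mu}Z_\mu(\tau)$. Collecting terms defines the functions $g_{K,\mu}$.

Their denominators are products of factors $1-q^{2j}w^{\lambda_\nu}$ and $1-q^{2j}w_k$. On the contour, each such factor $1-v$ has modulus at least a constant times $\tau\max(1,|v|)$. This gives (1), after enlarging $L_0$ independently of $K$. It also gives (3) for generic $\theta$. The restriction on $\theta$ is removed by (2), which we prove next.

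\smallskip
\emph{Step 5: analyticity.}
Fix $\tau_0=b_0^2$ and $\theta$ as in (2). For complex $b$ near $b_0$ and real $\theta'$ near $\theta$, put $\tau=b^2$ and integrate over $y=(b/b_0)(\theta'+i\eta)$, $\eta\in\RR^d$.

By Lemma \ref{Sest}(2), on this contour $\log|G_\kappa|$ is, up to $O(1)$, a homogeneous piecewise linear function of $\eta$ whose coefficients depend continuously on $(b,\theta')$. The factors $1-v$ in the denominators of $g_{K,\mu}$ remain comparable to $\max(1,|v|)$. So the exponential decay of the integrand at $(b_0,\theta)$ persists uniformly nearby. The integral is therefore holomorphic in $b$, and by Cauchy's theorem it does not depend on $\theta'$. For real $b$ the contour is vertical, with real part close to $\theta$. This proves (2).
\end{proof}

\section{Angle structures and the functional equation}\label{sec:angles}

Now let $M$ be hyperbolic. For $\alpha_1,\alpha_2,\alpha_3\geqslant0$ with sum $\pi$, let $v(\alpha_1,\alpha_2,\alpha_3)=\sum\Lambda(\alpha_k)$ be the volume of the ideal tetrahedron with these dihedral angles. Here $\Lambda(\alpha)=-\int_0^\alpha\log|2\sin s|\,ds$. We use the following consequence of the Epstein-Penner decomposition, obtained by subdividing its polyhedra and inserting flat tetrahedra.

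\begin{theorem}[\cite{EP}, {\cite[Section 1]{PP}}; see also \cite{GHRS}]\label{flat}
The manifold $M$ has an ideal triangulation by possibly flat hyperbolic ideal tetrahedra. Their dihedral angles add up to $2\pi$ around each edge, and their volumes add up to $\vol(M)$.
\end{theorem}

We compute the state sums with this triangulation.

\subsection{An inequality for one tetrahedron}

\begin{lemma}\label{legendre}
If $\varphi,\varphi',\varphi''\geqslant0$ have sum $\pi$, then for all $\eta\in\RR$
$$\Psi\Big(\frac{\varphi}{2\pi},\eta\Big)\geqslant\frac{\varphi'-\varphi''}2\,\eta+\frac{v(\varphi,\varphi',\varphi'')}{2\pi}.$$
In particular $\Psi(\varphi/2\pi,\eta)\geqslant\frac12(\pi-\varphi)|\eta|$.
\end{lemma}
\begin{proof}
By continuity and symmetry we may assume that $\varphi>0$ and $\varphi'\geqslant\varphi''>0$. Put $z=e^{i\varphi-2\pi\eta}$. By \eqref{Psi}, the derivative of the left side is $\frac12(\pi-\varphi)+\arg(1-z)$, which increases with $\eta$. So the left side minus $\frac12(\varphi'-\varphi'')\eta$ is smallest when $\arg(1-z)=-\varphi''$, which happens for some $\eta\geqslant0$. Its value there is
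$$\frac1{2\pi}\big(\Im\mathrm{Li}_2(z)+\arg(1-z)\log|z|\big).$$
The expression in parentheses is the Bloch-Wigner formula for the volume of the tetrahedron of shape $z$, whose angles are $\varphi,\varphi',\varphi''$.
\end{proof}

Attach real variables $\eta_k,\eta'_k$, $k=1,2,3$, to the three pairs of opposite edges of a tetrahedron. Let $t_1,\dots,t_4$ and $u_1,u_2,u_3$ be their face and quadrilateral sums, and put $u_0=0$.

\begin{lemma}\label{tetra}
Let $\alpha_1,\alpha_2,\alpha_3\geqslant0$ have sum $\pi$, and let $\kappa_k,\kappa'_k\in\{\pm1\}$. There is $\beta\in[0,\frac12]$ such that, for all values of the $\eta_k,\eta'_k$ and all $\zeta\in\RR$,
$$\sum_{i=1}^4\Psi(\beta,t_i-\zeta)+\sum_{k=0}^3\Psi\big(\tfrac12-\beta,u_k-\zeta\big)\geqslant\sum_{k=1}^3\alpha_k(\kappa_k\eta_k+\kappa'_k\eta'_k)+\frac{v(\alpha_1,\alpha_2,\alpha_3)}\pi .$$
\end{lemma}
\begin{proof}
Subtract half the sum of the six variables from $\zeta$ and from all the $t_i$ and $u_k$. Put $s_k=\eta_k+\eta'_k$ and $d_k=\eta_k-\eta_k'$. The $u_k$ become the four numbers $\frac12(\pm s_1\pm s_2\pm s_3)$ with a fixed product of signs. The $t_i$ become the four numbers $\frac12(\pm d_1\pm d_2\pm d_3)$ with a fixed product of signs.

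Each $P_k=\kappa_k\eta_k+\kappa_k'\eta_k'$ is either $\pm s_k$ or $\pm d_k$. The two quadruples play symmetric roles, with $\beta$ and $\frac12-\beta$ exchanged. So we may assume that $P_2=\pm s_2$ and $P_3=\pm s_3$. Write $\frac12-\beta=\varphi/2\pi$. By Lemma \ref{legendre}, the first sum is at least $\frac\varphi2\sum|t_i-\zeta|$.

\smallskip
\emph{Case 1: $P_1=\pm d_1$.} Take $\varphi=\alpha_1$. Two of the $t_i$ add up to $d_1$ and the other two add up to $-d_1$. So the first sum is at least $\alpha_1|d_1|\geqslant\alpha_1P_1$.

The $u_k$ split into two pairs, with differences $P_2+P_3$ and $P_2-P_3$. The first pair contributes at least $\frac12(\alpha_2+\alpha_3)(P_2+P_3)$. To the second pair apply Lemma \ref{legendre} with $(\varphi',\varphi'')=(\alpha_2,\alpha_3)$ and $(\alpha_3,\alpha_2)$. It contributes at least $\frac12(\alpha_2-\alpha_3)(P_2-P_3)+v(\alpha_1,\alpha_2,\alpha_3)/\pi$. Adding the three bounds gives the claim.

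\smallskip
\emph{Case 2: $P_1=\pm s_1$.} Since $\Psi$ is even in its second argument, we may change the signs of $\zeta$ and of all the $t_i,u_k$ simultaneously. After doing so if necessary, and relabeling, we have $u_0=\frac12(P_1+P_2+P_3)$ and $u_k=P_k-u_0$.

Take $\varphi$ with $0\leqslant\varphi\leqslant\min\alpha_k$. As $\sum t_i=0$, the first sum is at least $-2\varphi\zeta$. The term $k=0$ is at least $\frac12(\pi-\varphi)(u_0-\zeta)$. For $k=1,2,3$ apply Lemma \ref{legendre} with $(\varphi',\varphi'')=(\alpha_k-\varphi,\pi-\alpha_k)$. The terms in $\zeta$ cancel, and since $u_1+u_2+u_3=-u_0$, the total is at least
$$\sum_k\alpha_kP_k+\frac1{2\pi}\Big(3\Lambda(\varphi)+\sum_k\Lambda(\alpha_k-\varphi)-\sum_k\Lambda(\alpha_k)\Big).$$
It remains to choose $\varphi$ so that
\begin{equation}\label{brocard}
3\Lambda(\varphi)+\sum_k\Lambda(\alpha_k-\varphi)=3\sum_k\Lambda(\alpha_k).
\end{equation}

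If some $\alpha_k=0$, take $\varphi=0$; both sides vanish. Otherwise take the Brocard angle, defined by $\cot\varphi=\sum\cot\alpha_k$. It satisfies
$$\frac{\sin(\alpha_k-\varphi)}{\sin\varphi}=\frac{\sin^3\alpha_k}{\sin\alpha_1\sin\alpha_2\sin\alpha_3},$$
so $0<\varphi<\alpha_k$. Differentiate the difference of the two sides of \eqref{brocard}. By the last identity, the coefficient of $d\varphi$ vanishes and the coefficient of $d\alpha_k$ does not depend on $k$. Since $\sum d\alpha_k=0$, the difference is constant. At $\alpha_k=\pi/3$ it equals $6\Lambda(\pi/6)-9\Lambda(\pi/3)=0$.
\end{proof}

\subsection{Decay of the coefficients}
By Lemma \ref{finite}, we can choose a basis $Z_{\kappa_1},\dots,Z_{\kappa_D}$ of the span of the $Z_\kappa$ in $\mathcal V$. Write it as a column vector $\mathbf Z(\tau)$. Thus each $Z_\mu(\tau)$ is a linear combination of the entries of $\mathbf Z(\tau)$, with coefficients rational in $q$, for all but finitely many rational $\tau\in(0,1)$.

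Put $\epsilon=1/(8C_0)$ and $V=\vol(M)$. We call a function meromorphic on an interval if it is meromorphic on a complex neighborhood of that interval.

\begin{proposition}\label{decay}
There is a row vector $z(t)$, meromorphic on $(0,\epsilon)$, such that $TV(1/t)=z(t)\mathbf Z(t)$ for all but finitely many rational $t\in(0,\epsilon)$. For some $C$ and all small $t>0$ we have $\|z(t)\|\leqslant t^{-C}e^{-V/\pi t}$.
\end{proposition}
\begin{proof}
The coefficients in \eqref{signs}, taken at $\tau=1/t$, are analytic in $t>0$ and have modulus $1$. So it suffices to treat a single $Z_\kappa(1/t)$ with $\kappa_e=\pm1$ and $\kappa_\Delta=0$.

For each tetrahedron $\Delta$, let $\beta_\Delta$ be given by Lemma \ref{tetra} for its dihedral angles and the signs $\kappa_e$ of its edges. Put $\theta_e=\frac12$ and $\theta_\Delta=\frac32+\beta_\Delta$. For the face forms we have $\lambda_\nu(\theta)-\delta_\nu=\frac12$, so they contribute nothing to $U_\kappa(\theta,\eta)$. For the forms $z-t_i$, $u_k-z$ and $z$ the values are $\beta_\Delta$, $\frac12-\beta_\Delta$ and $\frac12+\beta_\Delta$. So $\Delta$ contributes minus the left side of the inequality of Lemma \ref{tetra}, with $\zeta=\eta_\Delta$.

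The angles around each edge add up to $2\pi$. Hence the linear terms from Lemma \ref{tetra} cancel $2\pi\kappa\cdot\eta$, and
$$U_\kappa(\theta,\eta)\leqslant-V/\pi\qquad\text{for all }\eta\in\RR^d.$$

Now replace each $\beta_\Delta$ by the nearest point of $[2C_0t,\frac12-2C_0t]$. This gives a point $\theta(t)\in\Omega(C_0t)$ that depends continuously on $t$ and lies within $O(t)$ of $\theta$. By \eqref{Gest} and the sentence following it, there is $L$ independent of $t\in(0,\epsilon)$ with
$$|G_\kappa(\theta(t)+i\eta)|\leqslant t^{-L}e^{L|\eta|}e^{-V/\pi t}.$$
Apply Proposition \ref{recip} with $\tau=t$ and one fixed $K\geqslant L+L_0$. The resulting coefficients $W_\mu(t)$ are real-analytic on $(0,\epsilon)$ and are bounded by $t^{-C}e^{-V/\pi t}$. Finally express the finitely many $Z_\mu$ in the basis $\mathbf Z$. The coefficients are rational in $q$, so near $t=0$ they cost at most a power of $t$.
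\end{proof}

\subsection{Eliminating the insertions}

\begin{proof}[Proof of Theorem \ref{functional}]
Fix an even integer $a>1/\epsilon$. Then $\gamma(t)=1/(a+t)$ maps $[0,\epsilon]$ onto a compact interval $I\subset(0,\epsilon)$. The point with $\theta_e=\frac12$ and $\theta_\Delta=\frac74$ lies in $\Omega(C_0\tau)$ for all $\tau\in I$. By \eqref{Gest}, each $G_{\kappa_i}$ is $O(e^{L|\eta|})$ over this point, with $L$ independent of $\tau\in I$. So Proposition \ref{recip}, with $K$ large, expresses $\mathbf Z(1/\tau)$ through $\mathbf Z(\tau)$ with coefficients meromorphic on $I$.

Since $1/\gamma(t)=a+t$ and $\mathbf Z$ has period $2$, we obtain
$$\mathbf Z(t)=\mathbf B(t)\,\mathbf Z(\gamma(t)),$$
where $\mathbf B$ is a $D\times D$ matrix that is meromorphic on the \emph{closed} interval $[0,\epsilon]$. Here and below, identities involving state sums hold for all but finitely many rational $t\in(0,\epsilon)$.

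Define row vectors $z_0=z$ and
$$z_k(t)=z(t)\,\mathbf B(t)\,\mathbf B(\gamma(t))\cdots\mathbf B(\gamma^{k-1}(t)),\qquad y_{k,j}(t)=z_{k-j}(\gamma^j(t))\quad(0\leqslant j\leqslant k).$$
They are meromorphic on $(0,\epsilon)$. By Proposition \ref{decay} and the periodicity of $TV$,
\begin{equation}\label{rows}
y_{k,j}(t)\,\mathbf Z(\gamma^k(t))=TV(1/\gamma^j(t))=\begin{cases}TV(1/t)&j=0,\\ TV(\gamma^{j-1}(t))&j\geqslant1.\end{cases}
\end{equation}
The row $y_{k,0}=z_k$ is bounded by $t^{-C}e^{-V/\pi t}$ near $0$, for some $C$. For $j\geqslant1$ the row $y_{k,j}$ is meromorphic at $t=0$, because $\gamma^j(0)\in I$.

Let $k$ be the least integer for which $y_{k,0},\dots,y_{k,k}$ are linearly dependent over the field of meromorphic functions on $(0,\epsilon)$. It exists, and $k\leqslant D$. We have $k\geqslant1$, because $TV(1/t)=1$ for infinitely many $t$, so that $z\neq0$.

By minimality, the rows $y_{k-1,0},\dots,y_{k-1,k-1}$ have a $k\times k$ minor that is not identically zero. By the identity theorem it is not identically zero on $I$. Since $y_{k,j+1}=y_{k-1,j}\circ\gamma$, the rows $y_{k,1},\dots,y_{k,k}$ are independent. Therefore
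$$y_{k,0}=\sum_{j=0}^{k-1}c_j\,y_{k,j+1}$$
for some meromorphic functions $c_j$.

By Cramer's rule each $c_j$ is a quotient of two minors. The denominator is a nonzero minor of $y_{k,1},\dots,y_{k,k}$. It is meromorphic at $0$, so it vanishes there to finite order at most. The numerator is linear in $y_{k,0}$, with coefficients meromorphic at $0$. Hence on some interval $(0,t_0)$ the $c_j$ are real-analytic and satisfy $|c_j(t)|\leqslant t^{-C}e^{-V/\pi t}$, with a new constant $C$.

Multiply the last relation by $\mathbf Z(\gamma^k(t))$ and use \eqref{rows}. Decreasing $t_0$ to exclude the finitely many exceptional rationals gives the theorem.
\end{proof}

\begin{remark}
At $t=2/r$ with $r$ odd, the left side of the functional equation is $1$. The term $j=0$ involves $TV_r(M,e^{2\pi i/r})$, and the coefficients are bounded by a power of $r$ times $e^{-r\vol(M)/2\pi}$. So one of the $k$ state sums on the right grows at least at the rate predicted by Chen and Yang \cite{CY}. The argument does not show that it is the one with $j=0$. If it were so for all large $r$, then \cite[Theorem 1.2]{DK} would give Conjecture \ref{AMU} for all surfaces with boundary.
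\end{remark}

\begin{thebibliography}{99}
\bibitem{AK} J. E. Andersen and R. Kashaev, \emph{A TQFT from quantum Teichm\"uller theory}, Comm. Math. Phys. 330 (2014).
\bibitem{AMU} J. E. Andersen, G. Masbaum and K. Ueno, \emph{Topological quantum field theory and the Nielsen-Thurston classification of $M(0,4)$}, Math. Proc. Cambridge Philos. Soc. 141 (2006).
\bibitem{BDKY} G. Belletti, R. Detcherry, E. Kalfagianni and T. Yang, \emph{Growth of quantum $6j$-symbols and applications to the volume conjecture}, J. Differential Geom. 120 (2022).
\bibitem{BePe} R. Benedetti and C. Petronio, \emph{On Roberts' proof of the Turaev-Walker theorem}, J. Knot Theory Ramifications 5 (1996).
\bibitem{BD} S. Bettin and S. Drappeau, \emph{Modularity and value distribution of quantum invariants of hyperbolic knots}, Math. Ann. 382 (2022).
\bibitem{BHMV} C. Blanchet, N. Habegger, G. Masbaum and P. Vogel, \emph{Topological quantum field theories derived from the Kauffman bracket}, Topology 34 (1995).
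\bibitem{Br} A. Brugui\`eres, \emph{Cat\'egories pr\'emodulaires, modularisations et invariants des vari\'et\'es de dimension 3}, Math. Ann. 316 (2000).
\bibitem{CY} Q. Chen and T. Yang, \emph{Volume conjectures for the Reshetikhin-Turaev and the Turaev-Viro invariants}, Quantum Topol. 9 (2018).
\bibitem{Det} R. Detcherry, \emph{The Andersen-Masbaum-Ueno conjecture for the derived subgroup of the Johnson kernel}, arXiv:2603.29397.
\bibitem{DK} R. Detcherry and E. Kalfagianni, \emph{Quantum representations and monodromies of fibered links}, Adv. Math. 351 (2019), arXiv:1711.03251.
\bibitem{DK2} R. Detcherry and E. Kalfagianni, \emph{Cosets of monodromies and quantum representations}, arXiv:2001.04518.
\bibitem{DKY} R. Detcherry, E. Kalfagianni and T. Yang, \emph{Turaev-Viro invariants, colored Jones polynomials and volume}, Quantum Topol. 9 (2018), arXiv:1701.07818.
\bibitem{EJ} J. K. Egsgaard and S. F. J{\o}rgensen, \emph{The homological content of the Jones representations at $q=-1$}, arXiv:1402.6059.
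\bibitem{EP} D. B. A. Epstein and R. C. Penner, \emph{Euclidean decompositions of noncompact hyperbolic manifolds}, J. Differential Geom. 27 (1988).
\bibitem{GHRS} S. Garoufalidis, C. D. Hodgson, J. H. Rubinstein and H. Segerman, \emph{1-efficient triangulations and the index of a cusped hyperbolic 3-manifold}, Geom. Topol. 19 (2015).
\bibitem{GK} S. Garoufalidis and R. Kashaev, \emph{Evaluation of state integrals at rational points}, Commun. Number Theory Phys. 9 (2015).
\bibitem{GW} S. Garoufalidis and C. Wheeler, \emph{Modular $q$-holonomic modules}, arXiv:2203.17029.
\bibitem{GZ} S. Garoufalidis and D. Zagier, \emph{Knots, perturbative series and quantum modularity}, arXiv:2111.06645.
\bibitem{KM} E. Kalfagianni and J. M. Melby, \emph{Constructions of $q$-hyperbolic knots}, arXiv:2304.00682.
\bibitem{Ku} S. Kumar, \emph{Fundamental shadow links realized as links in $S^3$}, arXiv:2005.11447.
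\bibitem{KK} N. Kurokawa and S. Koyama, \emph{Multiple sine functions}, Forum Math. 15 (2003).
\bibitem{LMSWY} T. Liu, S. Ming, X. Sun, B. Wu and T. Yang, \emph{$\mathrm U_{q\tilde q}\mathfrak{sl}(2;\RR)$ Turaev-Viro invariants for cusped $3$-manifolds}, arXiv:2608.16560.
\bibitem{MS} J. March\'e and R. Santharoubane, \emph{Asymptotics of quantum representations of surface groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).
\bibitem{PP} C. Petronio and J. Porti, \emph{Negatively oriented ideal triangulations and a proof of Thurston's hyperbolic Dehn filling theorem}, Expo. Math. 18 (2000).
\bibitem{Sab} C. Sabbah, \emph{Syst\`emes holonomes d'\'equations aux $q$-diff\'erences}, in: $D$-modules and microlocal geometry, de Gruyter, 1993.
\bibitem{San12} R. Santharoubane, \emph{Limits of the quantum $SO(3)$ representations for the one-holed torus}, J. Knot Theory Ramifications 21 (2012).
\bibitem{San17} R. Santharoubane, \emph{Action of $M(0,2n)$ on some kernel spaces coming from $SU(2)$-TQFT}, J. Lond. Math. Soc. 95 (2017).
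\bibitem{Shen} C. Shen, \emph{The Chen-Yang volume conjecture for long integral fillings of fundamental shadow links}, arXiv:2609.11839.
\bibitem{Th} W. P. Thurston, \emph{Hyperbolic structures on 3-manifolds, II: Surface groups and 3-manifolds which fiber over the circle}, arXiv:math/9801045.
\bibitem{Tu} V. G. Turaev, \emph{Quantum invariants of knots and 3-manifolds}, de Gruyter, 1994.
\bibitem{Wh} C. Wheeler, \emph{Quantum modularity for a closed hyperbolic three-manifold}, arXiv:2308.03265.
\end{thebibliography}

\end{document}
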